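# Extriangulated categories that do not embed in triangulated categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Extriangulated categories were introduced as an axiomatisation of the extension-closed subcategories of triangulated categories. We show that not all of them arise in this way. There are Hom-finite 0-Auslander counterexamples over every field. They admit no negative first extension, which disproves a conjecture of Gorsky, Nakaoka and Palu. No set of additional axioms, first-order or infinitary, characterises the embeddable categories. The proofs rest on a general method for twisting an extriangulated or triangulated category by a square-zero ring extension. The same method settles a problem of Fang–Gorsky–Palu–Plamondon–Pressland, disproves Bondarko's conjecture on strong weight complexes, gives a bounded t-structure with no realization functor, and answers a question of Schwede.

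## 1. Introduction

### 1.1. The problems and previous results

Extension-closed subcategories of triangulated categories are the model examples of the extriangulated categories of Nakaoka and Palu [NP]. Whether every extriangulated category is of this form is recorded as open in the introduction of [GNP1]. The best positive results assume an enhancement. They are due to Klemenc [Kl] for exact ∞-categories and to X. Chen [C1] for exact dg categories.

Gorsky, Nakaoka and Palu conjectured that balanced negative extensions exist even without an enhancement [GNP1, §5.5]. The least this requires is a *negative first extension* [GNP2, §7.1]. This is an additive bifunctor $\mathbb E^{-1}$ with connecting maps such that every conflation $X\to Y\to Z$ realising $\delta$ gives exact sequences

$$\mathbb E^{-1}(W,X)\to\mathbb E^{-1}(W,Y)\to\mathbb E^{-1}(W,Z)\to\mathcal C(W,X)\to\mathcal C(W,Y),$$

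$$\mathbb E^{-1}(Z,W)\to\mathbb E^{-1}(Y,W)\to\mathbb E^{-1}(X,W)\to\mathcal C(Z,W)\to\mathcal C(Y,W).$$

The connecting maps are natural in $W$ and in $\delta$. If $\Phi\colon\mathcal C\to\mathcal T$ is a fully faithful extriangulated functor to a triangulated category, then $\mathcal T(\Phi-,\Sigma^{-1}\Phi-)$ is a negative first extension.

In [GNP2] the same authors introduced 0-Auslander categories. An extriangulated category is *reduced 0-Auslander* if every object is the cone of an inflation between projectives, and $P\to0$ is an inflation for every projective $P$. Such a category is hereditary and has enough projectives and injectives. They constructed balanced negative extensions under extra hypotheses. They asked whether these exist for all hereditary categories with enough projectives and injectives [GNP2, Problem 7.8].

A related problem is posed in [FGPPP]. Is the quotient of any 0-Auslander category by the ideal generated by morphisms from injectives to projectives a homotopy category $K^{[-1,0]}(\mathcal A)$ of two-term complexes? The answer is yes for algebraic categories [C2], [FGPPP].

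Triangulated categories without enhancements are known [MSS], [RV], [DM], [HL], [Zh]. Being triangulated, they embed in themselves and have negative extensions.

### 1.2. Results

**Theorem A.** *There are essentially small, Krull–Schmidt, reduced 0-Auslander extriangulated categories that admit no negative first extension. One can choose:*

1. *for any prime $p$, an example with eleven indecomposable objects whose Hom and $\mathbb E$ groups are finite $p$-groups;*
2. *for any field $k$, a $k$-linear example whose Hom and $\mathbb E$ spaces are finite-dimensional.*

*These categories admit no fully faithful extriangulated functor to a triangulated category. In particular, they are not extension-closed subcategories of triangulated categories.*

This disproves the conjecture of [GNP1] and answers both parts of [GNP2, Problem 7.8] negatively.

One might hope that the definition in [NP] is only missing some axioms. Regard a small extriangulated category as a structure with three sorts: objects, morphisms and extensions. Its relations express source, target, addition, composition, the action of morphisms on extensions, and realisation. The logic $L_{\infty\kappa}$ extends first-order logic by allowing arbitrary conjunctions and quantification over fewer than $\kappa$ variables at once.

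**Theorem B.** *For every infinite regular cardinal $\kappa$ there are two reduced 0-Auslander categories satisfying the same sentences of $L_{\infty\kappa}$, with the following properties. The first is equivalent to an extension-closed subcategory of an algebraic triangulated category. The second has no negative first extension.*

*Hence no set of first-order or infinitary sentences characterises the extriangulated categories that embed in triangulated categories.*

Our method also applies to triangulated categories.

**Theorem C.**

1. *Over every field there is a Hom-finite Krull–Schmidt triangulated category $\mathcal T$ with a tilting object, with endomorphism algebra $A$, such that no exact functor $K^b(\operatorname{proj}A)\to\mathcal T$ or $\mathcal T\to K^b(\operatorname{proj}A)$ restricts to the identity of $\operatorname{proj}A$, even up to isomorphism. It carries a bounded weight structure with heart $\operatorname{proj}A$.*
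2. *The subcategory $\operatorname{proj}A*\Sigma\operatorname{proj}A$ of $\mathcal T$ is reduced 0-Auslander and has no nonzero morphisms from injectives to projectives. It is not equivalent, as an extriangulated category, to any $K^{[-1,0]}(\mathcal A)$.*
3. *There is a triangulated category with a bounded t-structure such that the inclusion of the heart $\mathcal H$ extends to no exact functor on $D^b(\mathcal H)$.*
4. *For every prime $p$ there is a triangulated category with an object $X$ such that $p\cdot1_{X/p}\ne0$, where $X/p$ is the cone of $p\cdot1_X$.*

Part 1 shows that Keller's tilting theorem [Ke] fails for general triangulated categories. It also disproves Bondarko's conjecture that the weight complex always lifts to an exact functor into the homotopy category of the heart [Bo, §3.3]. Such lifts exist in the presence of enhancements [Schn], [So]. Part 2 answers the problem of [FGPPP] negatively. Part 3 shows that the extra structure used to construct realization functors in [BBD], [Be] cannot be dispensed with. For odd $p$, part 4 solves [Schw, Open problem 6].

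### 1.3. The method

Theorem 3.1 deforms an extriangulated category using a functor to a semisimple category. In the simplest case it takes an $\mathbb F_p$-linear category and changes the endomorphism ring of one indecomposable object from $\mathbb F_p[\omega]/(\omega^2)$ to $\mathbb Z/p^2$. The octahedral axioms survive because an octahedron of vector spaces is a direct sum of diagrams defined over $\mathbb Z$.

The prototype is the triangulation of free $\mathbb Z/4$-modules in [MSS]. The underlying additive construction is a Baer sum of linear extensions in the sense of [BW]. The use of Hochschild classes of a function field follows [RV].

## 2. Preliminaries

### 2.1. Extriangulated categories

Write $\mathcal C^0(X,Y)=\mathcal C(X,Y)$ and $\mathcal C^1(X,Y)=\mathbb E(X,Y)$. Write $a\delta$ and $\delta c$ for $a_*\delta$ and $c^*\delta$. Products are thus defined whenever the total degree is at most one.

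A *triangle* $(f,g,\delta)$ is a conflation $X\xrightarrow fY\xrightarrow gZ$ together with an extension $\delta\in\mathcal C^1(Z,X)$ that it realises. A morphism $(a,b,c)\colon(f,g,\delta)\to(f',g',\delta')$ satisfies

$$bf=f'a,\qquad cg=g'b,\qquad a\delta=\delta'c.$$

An *octahedron* consists of four triangles

$$A\xrightarrow fB\xrightarrow{f'}D\overset{\alpha}{\dashrightarrow},\qquad B\xrightarrow gC\xrightarrow{g'}F\overset{\beta}{\dashrightarrow},\qquad A\xrightarrow hC\xrightarrow{h'}E\overset{\gamma}{\dashrightarrow},\qquad D\xrightarrow dE\xrightarrow eF\overset{f'\beta}{\dashrightarrow}$$

with $h=gf$, $g'=eh'$, $\alpha=\gamma d$, $h'g=df'$ and $f\gamma=\beta e$.

For an additive category with a biadditive functor $\mathbb E$, the axioms of [NP, Definition 2.12] amount to the following (see also [NP, Proposition 3.7]).

* **(T1)** Triangles are closed under isomorphisms and finite direct sums, and include $X\xrightarrow1X\to0$ and $0\to Z\xrightarrow1Z$. Every $\delta$ belongs to a triangle, unique up to an isomorphism $(1,b,1)$.
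* **(T2)** Given two triangles, any two of $a,b,c$ that satisfy the equation relating them can be completed to a morphism.
* **(T3)** Any two triangles with composable inflations are the first two triangles of an octahedron. Any two with composable deflations are the last two.

In a triangle, $gf$, $\delta g$ and $f\delta$ vanish. If two components of a morphism of triangles are invertible, so is the third [NP, Lemma 3.2, Corollary 3.6].

### 2.2. Standard diagrams

Let $\tilde R$ be a ring and $N$ an ideal with $N^2=0$, such that $R=\tilde R/N$ is von Neumann regular. Let $\mathcal W$ be the category of idempotent matrices over $\tilde R$, so that $\mathcal W\simeq\operatorname{proj}\tilde R$. We also write $N$ for the ideal of morphisms with entries in $N$, and put $\mathcal V=\mathcal W/N$.

Since idempotents lift, $\mathcal V\simeq\operatorname{proj}R$. This is an abelian category in which every short exact sequence splits. We have $N(V,V')=\operatorname{Hom}_R(V,V'\otimes_RN)$. Every lift to $\mathcal W$ of an isomorphism of $\mathcal V$ is invertible.

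A *diagram* is a representation of a quiver with finitely many nonzero terms. It is *thin* if, for some object $W$, each vertex carries $W$ or $0$ and each arrow carries $1_W$ or $0$. It is *standard* if it is isomorphic to a finite direct sum of thin diagrams. A *lift* of a diagram in $\mathcal V$ is a diagram in $\mathcal W$, on the same objects, that reduces to it.

Two facts follow by inspecting thin summands:

* The diagram obtained from a standard one by selecting some vertices and some paths between them is standard.
* A standard lift satisfies every relation "path $=$ path" or "path $=0$" that its reduction satisfies.

**Lemma 2.1.** *Let $\tilde V,\tilde V'$ be standard diagrams in $\mathcal W$ on the same quiver, with reductions $V,V'$. There are set-theoretic sections*

$$\sigma\colon\mathcal V(V_v,V'_v)\to\mathcal W(V_v,V'_v),$$

*one for each vertex $v$, with the following property. If $x_u,x_v$ commute with an arrow $u\to v$, then so do $\sigma x_u,\sigma x_v$.*

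*In particular, two standard lifts of the same diagram are isomorphic by an isomorphism that reduces to the identity.*

*Proof.* We may assume that the diagrams are sums of thin diagrams on objects $W_r$ and $W'_s$. For each pair $(r,s)$ choose a section $\mathcal V(W_r,W'_s)\to\mathcal W(W_r,W'_s)$ sending $0$ to $0$. Apply these sections entry by entry at every vertex.

Commutation with $u\to v$ is a list of equations of the forms $x_u^{sr}=x_v^{sr}$, $x_u^{sr}=0$ and $x_v^{sr}=0$. The sections preserve these equations. For the last assertion, apply $\sigma$ to the identity. ∎

A *mesh diagram* has vertices $m_n,t_n,b_n$ for $n\in\mathbb Z$, and arrows

$$m_n\to t_n\to m_{n+1},\qquad m_n\to b_n\to m_{n+1}.$$

The two composites $m_n\to m_{n+1}$ must agree. The composites $t_{n-1}\to m_n\to t_n$ and $b_{n-1}\to m_n\to b_n$ must vanish.

**Lemma 2.2.** *In $\mathcal V$, every pair of composable arrows, every bounded complex and every mesh diagram is standard and has a standard lift. This lift can be chosen to extend a given standard lift of the restriction to a subquiver.*

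*Proof.* A standard diagram has a standard lift: take the same thin summands in $\mathcal W$ and transport along lifts of the vertex isomorphisms. To extend a given lift on a subquiver, conjugate by the isomorphism of Lemma 2.1. It remains to prove standardness.

Two finite filtrations $F_\bullet,G_\bullet$ of an object of $\mathcal V$ can be split simultaneously, by choosing complements of $F_{i-1}\cap G_j+F_i\cap G_{j-1}$ in $F_i\cap G_j$.

For two composable arrows, split off the kernel of the first and the cokernel of the second. What remains is determined by two subobjects of the middle term, and is therefore standard. A bounded complex is the sum of its cohomology and of complexes $W\xrightarrow1W$.

Let $V$ be a mesh diagram, and let $c_n\colon V(m_n)\to V(m_{n+1})$ be the common composite. Put $W=\operatorname{im}c_n$. Choose a section $W\to V(m_n)$ and a retraction $V(m_{n+1})\to W$. Let $W_\square$ be the diagram with $W$ on the square $m_n,t_n,b_n,m_{n+1}$ and identities on its four sides.

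By the relations, $c_n$ is killed by both arrows leaving $m_{n+1}$ and by both arrows entering $m_n$. Hence the section and the retraction extend to morphisms $W_\square\to V\to W_\square$ with identity composite. The complementary summand has $c_n=0$. After finitely many such steps we may assume that all $c_n$ vanish.

Now split each $V(t_n)$ and $V(b_n)$ into the image of the incoming arrow and a complement. The outgoing arrow kills the image. So $V$ is a direct sum of diagrams supported on the stars

$$\{t_{n-1},b_{n-1}\}\to m_n\to\{t_n,b_n\},$$

with epimorphic outgoing arrows. After splitting off their kernels, we may assume that the incoming arrows are monomorphic. Such a star is determined by $V(m_n)$ with two filtrations $\operatorname{im}\subseteq\ker$, one from the $t$-arrows and one from the $b$-arrows. Splitting them simultaneously decomposes the star into thin diagrams. ∎

## 3. The twisting theorem

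A *graded object* is a family $V=(V^j)_{j\in\mathbb Z}$ of objects of $\mathcal W$, almost all zero. Put

$$\mathcal W^i(V,V')=\prod_j\mathcal W(V^j,V'^{\,j+i}),$$

and define $\mathcal V^i$ and $N^i$ in the same way. Since $N^2=0$, the ideal $N^\bullet$ is a bimodule over $\mathcal V^\bullet$.

A *twisting datum* on an extriangulated category $\mathcal C$ consists of a graded object $\mu X$ for each $X$, and additive maps

$$\mu\colon\mathcal C^i(X,Y)\to\mathcal V^i(\mu X,\mu Y),\qquad w\colon N^i(\mu X,\mu Y)\to\mathcal C^i(X,Y)\qquad(i=0,1).$$

We require that $\mu$ preserve identities and products and that, in total degree at most one,

$$w(\mu(g)\xi)=g\,w(\xi),\qquad w(\xi\mu(f))=w(\xi)f,\qquad\mu w=0.$$

In particular $\operatorname{im}w$ is an ideal of square zero.

The *twist* $\mathcal C_w$ has the same objects as $\mathcal C$, and

$$\mathcal C_w^i(X,Y)=\frac{\{(f,\tilde f)\in\mathcal C^i(X,Y)\times\mathcal W^i(\mu X,\mu Y):\tilde f\text{ lifts }\mu f\}}{\{(w(\xi),-\xi):\xi\in N^i(\mu X,\mu Y)\}}.$$

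Products are taken componentwise. They are well defined by the conditions on $w$. Write $[f,\tilde f]$ for the class of a pair, and put $\mu[f,\tilde f]=\mu f$. We will use two facts.

* **(F1)** For every $u\in\mathcal C_w^i(X,Y)$ and every lift $\tilde f$ of $\mu u$, there is exactly one $f$ with $u=[f,\tilde f]$.
* **(F2)** A morphism $[f,\tilde f]$ is invertible if and only if $f$ is.

The first is immediate from the definition. The second holds because $N$ and $\operatorname{im}w$ have square zero.

The category $\mathcal C_w$ is additive. Indeed, $\mu$ sends a biproduct diagram to a biproduct diagram, and the latter lifts to $\mathcal W$.

A triangle $(f,g,\delta)$ of $\mathcal C$ gives a bounded complex

$$\cdots\to\mu^jX\to\mu^jY\to\mu^jZ\to\mu^{j+1}X\to\cdots.$$

We define the *triangles of $\mathcal C_w$* to be the triples $([f,\tilde f],[g,\tilde g],[\delta,\tilde\delta])$, where $(f,g,\delta)$ is a triangle of $\mathcal C$ and $(\tilde f,\tilde g,\tilde\delta)$ is a standard lift of this complex.

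**Theorem 3.1.** *With these triangles, $\mathcal C_w$ is an extriangulated category.*

*Proof.* **(T2).** Take two triangles of $\mathcal C_w$, presented as in the definition. Apply Lemma 2.1 to their standard complexes to obtain sections $\sigma$. Suppose that $v[f,\tilde f]=[f',\tilde f']u$. By (F1), write

$$u=[a,\sigma\mu u],\qquad v=[b,\sigma\mu v].$$

The square commutes after applying $\mu$, so $(\sigma\mu v)\tilde f=\tilde f'(\sigma\mu u)$. The uniqueness in (F1) then gives $bf=f'a$.

Complete $(a,b)$ to a morphism of triangles $(a,b,c)$ in $\mathcal C$. By Lemma 2.1, $(u,v,[c,\sigma\mu c])$ is a morphism in $\mathcal C_w$. The other two cases of (T2) are the same argument applied to the other two squares.

By (F2), *if the two given components are invertible, then so is the completion just constructed.*

**(T1).** Triangles of $\mathcal C$ and standard diagrams are both closed under isomorphisms and direct sums. By (F2), the same holds for triangles of $\mathcal C_w$. The two trivial triangles have evident standard lifts.

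Write a given extension as $[\delta,\tilde\delta]$ with $\tilde\delta$ standard. Choose a triangle $(f,g,\delta)$ of $\mathcal C$. By Lemma 2.2, $\tilde\delta$ extends to a standard lift of its complex. This realises the extension. Uniqueness follows from the last sentence of the proof of (T2).

**(T3).** We first prove a claim: *if $u=[f,\tilde f]$ is an inflation of $\mathcal C_w$ and $\tilde f$ is standard, then $f$ is an inflation of $\mathcal C$.*

By definition $u=[f_0,\tilde f_0]$, with $f_0$ an inflation and $\tilde f_0$ standard. Lemma 2.1 gives $\tilde f=\tilde b\tilde f_0\tilde a^{-1}$, where $\tilde a,\tilde b$ lift identities. Write the identities of the source and target of $u$ as $[a,\tilde a]$ and $[b,\tilde b]$. By (F2), $a$ and $b$ are invertible. By (F1), $f=bf_0a^{-1}$. This proves the claim, and the same argument applies to deflations.

Now let $\tau_1,\tau_2$ be triangles of $\mathcal C_w$ with inflations $u\colon A\to B$ and $v\colon B\to C$. Choose a standard lift $(\tilde f,\tilde g)$ of $\mu A\to\mu B\to\mu C$, and write $u=[f,\tilde f]$ and $v=[g,\tilde g]$. By the claim, $f$ and $g$ are inflations. They therefore lie in an octahedron of $\mathcal C$, for which we use the notation of §2.1.

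Applying $\mu$ to $f,g,f',h',d,e,\beta,\gamma$ gives a mesh diagram. Its middle vertices are $m_{2j}=\mu^jB$ and $m_{2j+1}=\mu^jE$, and its squares are

$$\mu^jB\to\{\mu^jC,\ \mu^jD\}\to\mu^jE\to\{\mu^jF,\ \mu^{j+1}A\}\to\mu^{j+1}B.$$

They commute because $h'g=df'$ and $\beta e=f\gamma$. The relations

$$f'f=0,\qquad g\beta=0,\qquad ed=0,\qquad\gamma h'=0$$

pair the two arrows entering each middle vertex with the two arrows leaving it. So the side vertices can be labelled $t_n,b_n$ as required.

By Lemma 2.2, $(\tilde f,\tilde g)$ extends to a standard lift of this mesh diagram. Lift $h,g',\alpha,f'\beta$ by the corresponding products. All the equations of an octahedron then hold in both components. The lifted complex of each of the four triangles consists of vertices and paths of the lifted mesh, so it is standard.

We have obtained an octahedron of $\mathcal C_w$ whose first two triangles begin with $u$ and $v$. By the proof of (T2), these are isomorphic to $\tau_1,\tau_2$ through isomorphisms $(1,1,c_1)$ and $(1,1,c_2)$. Transporting the octahedron along $c_1$ and $c_2$ proves the first half of (T3). The second half is proved in the same way, starting from $C\to E\to F$. ∎

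**Proposition 3.2.**

1. *The group $\mathcal C_w^i(X,Y)$ vanishes exactly when $\mathcal C^i(X,Y)$ does. Three objects are the terms of a triangle in $\mathcal C_w$ exactly when they are in $\mathcal C$. In particular, twisting preserves projectives, injectives and the reduced 0-Auslander property.*
2. *Twisting preserves the Krull–Schmidt property, the isomorphism classes of indecomposables, and the cardinalities of Hom and $\mathbb E$ groups. If all data are $k$-linear, then $\mathcal C_w$ is $k$-linear and dimensions are preserved.*
3. *Suppose that $\mathcal C$ is triangulated, that $\mu^j\Sigma=\mu^{j+1}$, and that $w$ commutes with $\Sigma$. Suppose also that $\mu$ and $w$ are defined in degree one through $\mathcal C^1=\mathcal C(-,\Sigma-)$. Then $\mathcal C_w$ is triangulated.*
4. *If $\tilde R\to R$ has a ring section, then $\mathcal C_w\cong\mathcal C$ as extriangulated categories.*

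*Proof.* There is an exact sequence

$$0\to\operatorname{im}w\to\mathcal C_w^i(X,Y)\to\mathcal C^i(X,Y)/\operatorname{im}w\to0,$$

with maps $g\mapsto[g,0]$ and $[f,\tilde f]\mapsto f$. So the two categories have a common quotient by square-zero ideals. Together with Lemma 2.2, this gives parts 1 and 2.

In part 3, applying $\Sigma$ to $f$ and shifting $\tilde f$ defines an autoequivalence $\Sigma$ of $\mathcal C_w$ with $\mathcal C_w^1=\mathcal C_w(-,\Sigma-)$. An extriangulated category of this form is triangulated [NP, Proposition 3.22].

In part 4, a ring section gives an additive functor $s\colon\mathcal V\to\mathcal W$ lifting the identity. The idempotent $s(\bar e)$ is isomorphic to $e$ by a lift of the identity, so we may arrange that $s$ is the identity on objects. The functor $f\mapsto[f,s\mu f]$ is bijective on morphisms and on extensions by (F1). It preserves triangles because $s$ preserves standard diagrams. ∎

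## 4. Three ring extensions

A *coefficient system* consists of $(\tilde R,N)$ as in §2.2, a ring homomorphism $\nu\colon B\to R$, a $B$-bimodule $L$, and a $B$-bimodule map $\lambda\colon N\to L$. It determines a square-zero extension of $B$ by $L$:

$$\tilde B=\frac{\{(b,l,r)\in(B\ltimes L)\times\tilde R:\ r\text{ lifts }\nu(b)\}}{\{(0,\lambda(n),-n):n\in N\}}.$$

If $\nu$ and $\lambda$ are identities, then $\tilde B=\tilde R$. We say that the system *splits* if $\tilde B\to B$ has a ring section. Sections are not assumed linear over any field.

**Example 4.1.** Take $\tilde R=\mathbb Z/p^2$ and $N=(p)$, with $\nu$ and $\lambda$ identities. This system does not split.

**Example 4.2.** Let $k$ be any field and $K=k(t_1,t_2)$. Give $\tilde K=K\oplus K\hbar$ the associative product

$$(f+f'\hbar)(g+g'\hbar)=fg+(fg'+f'g+\partial_1f\,\partial_2g)\hbar.$$

Put $\tilde R=M_3(\tilde K)$ and $N=M_3(K)\hbar$, so that $R=M_3(K)$.

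Let $S=k[x_0,x_1,x_2]$ with its usual grading, and index $3\times3$ matrices by $0,1,2$. Let $B$ be the algebra of matrices with $b_{ij}\in S_{i-j}$. This is the Beilinson algebra of $\mathbb P^2$. Let $H$ be the $B$-bimodule of matrices with $h_{ij}\in S_{3+i-j}$. Put

$$L=\operatorname{Hom}_k(H,k),\qquad(b\,l\,b')(h)=l(b'hb).$$

Both $B$ and $L$ are finite-dimensional.

Let a bar denote the substitution $(x_0,x_1,x_2)=(1,t_1,t_2)$. Choose a $k$-linear map $\ell\colon K\to k$ with $\ell(1)=1$, and set

$$\nu(b)=\bar b,\qquad\lambda(n\hbar)(h)=\ell(\operatorname{tr}(n\bar h)).$$

Cyclicity of the trace shows that $\lambda$ is a bimodule map.

*This system does not split.* The extension $\tilde B$ is given by the cocycle $c(b,b')=\lambda(\partial_1\bar b\,\partial_2\bar b'\,\hbar)$. A ring section would give a map $\eta\colon B\to L$ with

$$c(b,b')(h)=\eta(bb')(h)-\eta(b')(hb)-\eta(b)(b'h).$$

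For a permutation $\pi$ of $\{0,1,2\}$, substitute

$$b=x_{\pi(1)}E_{21},\qquad b'=x_{\pi(2)}E_{10},\qquad h=x_{\pi(0)}E_{02},$$

and take the alternating sum over $\pi$. Each term on the right is symmetric in two of the three variables, so the right side sums to zero. The left side sums to

$$\ell\left(\det\begin{pmatrix}1&t_1&t_2\\0&1&0\\0&0&1\end{pmatrix}\right)=1,$$

a contradiction.

**Example 4.3.** This is a variant of the classical failure to lift uncountable families of orthogonal idempotents [Ze]. Fix a field $k$, an infinite regular cardinal $\kappa$ and a set $\Gamma$.

Let $R^+$ be the algebra of finitely supported functions $\Gamma\to k$, with its basis of orthogonal idempotents $e_\alpha$. Let $N_\Gamma$ consist of the functions $\Gamma\times\Gamma\to k$ with support of cardinality less than $\kappa$. Let $R^+$ act on the left through the first coordinate and on the right through the second. Define $\tilde R_\Gamma$ by adjoining a unit to the associative $k$-algebra $R^+\oplus N_\Gamma$ with product

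$$(r,n)(r',n')=(rr',\ rn'+nr'+r\otimes r').$$

The quotient $R_\Gamma=k\oplus R^+$ is von Neumann regular. Take $\nu$ and $\lambda$ to be identities.

*If $\Gamma=\kappa$, the system splits.* Let $-n_\alpha$ be the indicator function of $\{(\beta,\gamma):\max(\beta,\gamma)=\alpha\}$. Then $e_\alpha n_\beta+n_\alpha e_\beta+e_\alpha\otimes e_\beta$ equals $n_\alpha$ if $\alpha=\beta$, and $0$ otherwise. So the $(e_\alpha,n_\alpha)$ are orthogonal idempotents, and they define a section.

*If $|\Gamma|>\kappa$, the system does not split.* A section would give orthogonal idempotents $(e_\alpha,n_\alpha)$, and hence

$$n_\alpha(\alpha,\beta)+n_\beta(\alpha,\beta)=-1\qquad(\alpha\ne\beta).$$

Fix $\Gamma_0\subset\Gamma$ of cardinality $\kappa$. By counting, there is $\beta\notin\Gamma_0$ with $n_\alpha(\alpha,\beta)=0$ for all $\alpha\in\Gamma_0$. The support of $n_\beta$ then contains $\Gamma_0\times\{\beta\}$, which is too large.

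## 5. Proof of Theorem A

Fix a coefficient system. For $V,V'\in\operatorname{proj}B$, write $L(V,V')=\operatorname{Hom}_B(V,V'\otimes_BL)$.

### 5.1. An algebraic 0-Auslander category

Consider the quiver with relations

$$P_3\xrightarrow dP_2\xrightarrow dP_1\xrightarrow dP_0,\qquad d^2=0.$$

Let $\mathcal P$ be the additive category of formal sums $\bigoplus_iV_iP_i$ with $V_i\in\operatorname{proj}B$. The group $\mathcal P(VP_i,V'P_j)$ is $\operatorname{Hom}_B(V,V')$ if $j=i$, is $\operatorname{Hom}_B(V,V')d$ if $j=i-1$, and is zero otherwise. We abbreviate $BP_i$ to $P_i$.

Define a $\mathcal P$-bimodule $M$ by

$$M(VP_i,V'P_j)=L(V,V')\,m_{ij}\quad\text{for }(i,j)\in\{(3,2),(3,1),(2,1),(2,0)\},$$

and by zero for all other pairs. The arrows act by

$$d\,m_{32}=m_{31}=m_{21}\,d,\qquad d\,m_{21}=m_{20}.$$

All other products of an $m_{ij}$ with an arrow are zero. Every product of an $m_{ij}$ with two arrows vanishes, so this is a bimodule.

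Regard $\mathcal P\oplus M[1]$ as a dg category with zero differential, with $M$ in degree $-1$ and $M^2=0$. Let $\mathcal C$ be the full subcategory of its triangulated hull on the cones $X=(X_1\xrightarrow{d_X}X_0)$ of morphisms of $\mathcal P$. It is extension-closed and reduced 0-Auslander [GNP2, §3.3.8], [C2].

The Hom complex between two cones is the direct sum of its $\mathcal P$-part and its $M$-part. With $\mathcal K=K^{[-1,0]}(\mathcal P)$, this gives

$$\mathcal C(X,Y)=\mathcal K(X,Y)\oplus\mathcal D(X,Y),\qquad\mathcal D(X,Y)=\frac{M(X_1,Y_0)}{d_YM(X_1,Y_1)+M(X_0,Y_0)d_X}.$$

Chain maps act on $\mathcal D$ by $gmf=g_0mf_1$, and $\mathcal D^2=0$. The bifunctor $\mathbb E$ is that of $\mathcal K$, and $\mathcal D$ acts on it by zero. Put $VU_i=(VP_i\xrightarrow dVP_{i-1})$ and $U_i=BU_i$.

### 5.2. A twisting datum

Suppose first that $\nu$ and $\lambda$ are identities, and identify $\operatorname{proj}B$ with $\mathcal V$. Then every object is isomorphic to a direct sum of objects of the eleven types

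$$VP_i,\quad\Sigma VP_i\quad(0\le i\le3),\qquad VU_i\quad(1\le i\le3).\tag{5.1}$$

Indeed, each morphism of $\mathcal V$ is isomorphic to the direct sum of an identity and a zero map. By cancelling contractible summands we may therefore assume that all components $VP_i\to V'P_i$ of the differential vanish. The remaining complex is a sum of stalks and of maps $VP_i\to V'P_{i-1}$, and each such map splits in the same way.

Fix a decomposition of each $X$. Let $\mu X$ be the coefficient $V$ of $U_3$, placed in degree zero. For a morphism $f$, let $\mu f$ be its component in $\mathcal K(VU_3,V'U_3)=\mathcal V(V,V')$.

This is a functor. A nonzero composite of chain maps $VU_3\to Z\to V'U_3$ has nonzero components on both $P_3$ and $P_2$. If $Z$ is in the list (5.1), this forces $Z$ to be of type $U_3$.

For $\xi\in N(\mu X,\mu Y)$, define

$$w(\xi)=\xi m_{32}\in\mathcal D((\mu X)U_3,(\mu Y)U_3)\subseteq\mathcal C(X,Y).$$

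To see that $w$ is a bimodule map, it suffices to show that $\xi m_{32}$ is killed by all chain maps to or from an object $Z$ of one of the other ten types.

* Let $g\colon V'U_3\to Z$. The element $g_0\xi m_{32}$ can be nonzero only if $Z_0$ is of type $P_1$ or $P_2$. In the first case it vanishes in $\mathcal D$, because $m_{31}=m_{21}d$. In the second case $Z$ is a stalk, and $g_0d=0$ forces $g_0=0$.
* Let $f\colon Z\to VU_3$. The component $f_1$ can be nonzero only if $Z$ is of type $\Sigma P_3$. In that case $df_1=0$ forces $f_1=0$.

Since $\mu$ kills $\mathcal D$, we have $\mu w=0$. In degree one both $\mu$ and $w$ are zero, and the required identities hold because $\mathcal D$ kills $\mathbb E$. So $(\mu,w)$ is a twisting datum.

For a general coefficient system, mark the construction just made for $(R,N)$ with a subscript $R$. Base change gives a functor $\nu\colon\mathcal C\to\mathcal K\to\mathcal K_R$. The map $\lambda$ induces maps $\mathcal D_R(\nu X,\nu Y)\to\mathcal D(X,Y)$, natural in $X$ and $Y$. Then

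$$\mu=\mu_R\,\nu,\qquad w=\lambda\,w_R$$

is a twisting datum on $\mathcal C$. By Theorem 3.1 and Proposition 3.2, $\mathcal C_w$ is a reduced 0-Auslander extriangulated category.

### 5.3. The obstruction

**Theorem 5.1.** *If $\mathcal C_w$ has a negative first extension, then the coefficient system splits.*

*Proof.* Put

$$X=U_3,\quad I=\Sigma P_3,\quad J=\Sigma P_2,\qquad Q=P_1,\quad P=P_0,\quad Y=U_1.$$

We have $\mu X=R$, and $\mu$ vanishes on the other five objects. So the evident conflations of $\mathcal C$ give conflations

$$X\xrightarrow iI\xrightarrow jJ,\qquad Q\xrightarrow qP\xrightarrow\pi Y$$

of $\mathcal C_w$. Among the Hom groups between these six objects, the twist changes only $\operatorname{End}(X)$. It changes from $B\ltimes Lm_{32}$ to $\tilde B$.

Let $a\colon X\to Q$ be the chain map given by $d\colon P_2\to P_1$. The formula of §5.1 gives

$$\mathcal C_w(X,Q)=Ba\cong B,\qquad\mathcal C_w(X,P)=0,\qquad\mathcal C_w(I,X)=Lm_{32},$$

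$$\mathcal C_w(I,Q)=Lm_{31},\qquad\mathcal C_w(J,Q)=Lm_{21},\qquad\mathcal C_w(J,P)=Lm_{20}.$$

Consequently, composition with $j$ and with $q$ gives bijections

$$\mathcal C_w(I,Q)\xleftarrow{\ \sim\ }\mathcal C_w(J,Q)\xrightarrow{\ \sim\ }\mathcal C_w(J,P).\tag{5.2}$$

For $l\in L$, put $r_l=lm_{32}\colon I\to X$. Then

$$r_l\,i=l\in\tilde B,\qquad a\,r_l=lm_{31}.\tag{5.3}$$

Let $F$ be a negative first extension. We write the action of morphisms on $F$ as composition. The two conflations have connecting maps

$$\partial\colon F(-,Y)\to\mathcal C_w(-,Q),\qquad\partial'\colon F(X,-)\to\mathcal C_w(J,-).$$

Let $F_0$ be the kernel of $\partial$ on $F(X,Y)$.

*Step 1: $F_0=F(I,Y)\,i$.* For $\psi\in F(I,Y)$, the morphism $\partial\psi$ factors through $j$ by (5.2). Hence $\partial(\psi i)=(\partial\psi)i=0$.

Conversely, an element of $F_0$ has the form $\pi\chi$ with $\chi\in F(X,P)$. By (5.2), $\partial'\chi$ factors through $q$, so $\partial'(\pi\chi)=0$. By exactness, $\pi\chi\in F(I,Y)i$.

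*Step 2: if $\psi\in F(I,Y)$ and $\psi i=0$, then $\partial\psi=0$.* By exactness, $\psi=\chi j$ with $\chi\in F(J,Y)$. Since $q\,\partial\chi=0$, (5.2) gives $\partial\chi=0$. Hence $\partial\psi=(\partial\chi)j=0$.

By Steps 1 and 2, there is an additive map $\theta\colon F_0\to L$ defined by

$$\partial\psi=\theta(\psi i)\,m_{31}.$$

By exactness, its kernel is $\pi F(I,P)i$.

*Step 3: the section.* The ring $B$ acts by endomorphisms of the triangle $Q\to P\to Y$. So $F(X,Y)$ is a $(B,\tilde B)$-bimodule, and $\partial$ is left $B$-linear. If $\tilde b\in\tilde B$ lifts $b\in B$, then $b\pi=\pi b$ and $i\tilde b=bi$. Hence $\ker\theta$ is a sub-bimodule. Put $\bar F=F(X,Y)/\ker\theta$.

Since $qa=0$, there is $\varphi\in F(X,Y)$ with $\partial\varphi=a$. We have $\partial(\varphi\tilde b)=a\tilde b=ba$. By (5.3), we also have

$$\theta(\varphi l)=\theta((\varphi r_l)i)=l\qquad(l\in L).$$

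Thus the map $\tilde B\to\bar F$, $\tilde b\mapsto\varphi\tilde b$, induces bijections $L\to F_0/\ker\theta$ and $B\to F(X,Y)/F_0$. It is therefore bijective.

Define $s\colon B\to\tilde B$ by the equation $b\varphi=\varphi s(b)$ in $\bar F$. As $\bar F$ is a bimodule, $s$ is a ring homomorphism. Applying $\partial$ shows that $s$ is a section. ∎

*Proof of Theorem A.* Apply Theorem 5.1 to Examples 4.1 and 4.2. In both cases $\mathcal P$ is the category of projectives over a finite-dimensional algebra, and $M$ is finite-dimensional. So $\mathcal C$ is Krull–Schmidt with finite-dimensional Hom and $\mathbb E$ spaces. For Example 4.1 the ground field is $\mathbb F_p$, and (5.1) lists the eleven indecomposables. Proposition 3.2 transfers the asserted properties to $\mathcal C_w$.

As noted in §1.1, a fully faithful extriangulated functor to a triangulated category would give a negative first extension. ∎

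For Example 4.1 the contradiction is particularly simple. We have $p\cdot1_Y=0$, so $p\varphi=0$. But $p\cdot1_X$ is a nonzero element of $L$, so $\theta(p\varphi)\ne0$. This argument does not use naturality of the connecting maps in $\delta$.

## 6. Proof of Theorem B

Let $\mathcal E(\Gamma)$ be the category $\mathcal C_w$ of §5 for Example 4.3. To avoid choices, take as its objects the formal sums of the eleven types (5.1), with idempotent matrices over $\tilde R_\Gamma$ as coefficients.

By Proposition 3.2(4), $\mathcal E(\kappa)$ is isomorphic to its untwisted version. So it is equivalent to an extension-closed subcategory of an algebraic triangulated category. By Theorem 5.1, $\mathcal E(\kappa^+)$ has no negative first extension. It remains to show that these two categories satisfy the same sentences. We use a standard back-and-forth argument, as in [Fe].

Objects, morphisms and extensions of $\mathcal E(\Gamma)$ are represented by finitely many matrices over $\tilde R_\Gamma$. Each basic relation among them, including equality, holds exactly when finitely many further matrices satisfy certain equations. For triangles, these matrices record representatives of the three entries, an isomorphism with a mapping cone sequence, and a decomposition into thin diagrams.

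Hence an injection $\Gamma\to\Gamma'$ induces a homomorphism of structures $\mathcal E(\Gamma)\to\mathcal E(\Gamma')$. Moreover, $\tilde R_\Gamma$ is the directed union of the $\tilde R_S$ with $S\subseteq\Gamma$ and $|S|<\kappa$. Therefore

$$\mathcal E(\Gamma)=\varinjlim_{|S|<\kappa}\mathcal E(S).\tag{6.1}$$

Let $\Gamma_1,\Gamma_2$ have cardinality at least $\kappa$. Consider a set $S$ with $|S|<\kappa$, injections $\iota_n\colon S\to\Gamma_n$ for $n=1,2$, and a tuple $\mathbf a$ in $\mathcal E(S)$ of length less than $\kappa$. We claim that

$$\mathcal E(\Gamma_1)\models\phi(\iota_1\mathbf a)\iff\mathcal E(\Gamma_2)\models\phi(\iota_2\mathbf a)$$

for every formula $\phi$ of $L_{\infty\kappa}$. We argue by induction on $\phi$, for all such data at once. Note that whenever one injection is extended to a set $S'\supseteq S$ with $|S'|<\kappa$, the other can be extended too.

By (6.1), an atomic formula that holds on one side already holds in some such $\mathcal E(S')$. It therefore holds on the other side. Negations and conjunctions are immediate. For an existential formula, the fewer than $\kappa$ witnesses on one side come from a single $\mathcal E(S')$, because $\kappa$ is regular. The induction hypothesis then transfers them to the other side.

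This proves the claim. Taking $S=\emptyset$, $\Gamma_1=\kappa$ and $\Gamma_2=\kappa^+$ gives the first assertion of Theorem B. The second follows because any set of infinitary sentences lies in $L_{\infty\kappa}$ for some regular $\kappa$. ∎

A non-axiomatisability result for *enhanced* triangulated categories, proved by different methods, appears in [Zh].

## 7. Proof of Theorem C

### 7.1. Twisting the derived category of the dual numbers

In Examples 4.1 and 4.2, $R$ is a matrix ring over a field $K$, and $N\cong R$ as a bimodule. By Morita equivalence we may regard $\mathcal V$ as the category of finite-dimensional $K$-vector spaces, with $N(V,V')=\operatorname{Hom}_K(V,V')$.

Let $\Lambda=K[\varepsilon]/(\varepsilon^2)$ and $\mathcal T_K=D^b(\operatorname{mod}\Lambda)$. This category is Hom-finite and Krull–Schmidt. Let $U=(\Lambda\xrightarrow\varepsilon\Lambda)$, in degrees $-1$ and $0$. For $Z\in\{\Lambda,U\}$ we have

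$$\operatorname{End}(Z)=K[\omega]/(\omega^2),$$

where $\omega$ is multiplication by $\varepsilon$ in degree $0$ and is zero elsewhere.

*The morphism $\omega$ is killed on both sides by all radical morphisms.* Indeed, $\Lambda$ is symmetric and $Z$ is perfect. So there is a linear form $t$ on $\operatorname{End}(Z)$ such that $(f,g)\mapsto t(fg)$ is a perfect pairing between $\operatorname{Hom}(X,Z)$ and $\operatorname{Hom}(Z,X)$ for every $X$ [Ha, §I.4]. If $f$ or $g$ is radical, then $fg\in K\omega$, and so $t(\omega fg)=t(fg\omega)=0$. Nondegeneracy gives $\omega f=0$ for radical $f$, and $g\omega=0$ for radical $g$.

For each $X$ fix a decomposition

$$X\cong(\mu^0X\otimes_KZ)\oplus X',$$

where $X'$ has no summand isomorphic to $Z$. Let $\mu^0f$ be the component of $f$ between the first summands, taken modulo $\omega$. This is an additive functor. Let $w^0(\xi)$ be $\xi\otimes\omega$ on the first summands and zero elsewhere. By the previous paragraph, $w^0$ is a bimodule map. Put

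$$\mu^j=\mu^0\Sigma^j,\qquad w((\xi_j)_j)=\sum_j\Sigma^{-j}w^0(\xi_j).$$

Define $\mu$ and $w$ in degree one through $\mathbb E=\operatorname{Hom}(-,\Sigma-)$.

Each $\mu X$ has finitely many nonzero terms. The image of $w$ is radical, so $\mu w=0$. We obtain a twisting datum $(\mu_Z,w_Z)$ satisfying the hypotheses of Proposition 3.2(3).

### 7.2. Parts 3 and 4

Use Example 4.1, so that $K=\mathbb F_p$.

*Part 3.* Twist $\mathcal T_K$ by $(\mu_U,w_U)$. By Proposition 3.2(1), the usual classes $D^{\le0}$ and $D^{\ge0}$ form a bounded t-structure on the twist. Since $\mu_U$ vanishes on modules, its heart is $\operatorname{mod}\Lambda$.

In the twist, $U$ is still the cone of $\varepsilon\colon\Lambda\to\Lambda$, but

$$p\cdot1_U=[0,p]=[\omega,0]\ne0.$$

An exact functor from $D^b(\operatorname{mod}\Lambda)$ extending the inclusion of the heart would send $U$ to an object isomorphic to $U$. This is impossible, because $p\cdot1_U=0$ in the source.

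*Part 4.* Twist $\mathcal T_K$ by $\mu=\mu_\Lambda\oplus\mu_U$, where $w$ applies $w_\Lambda$ and $w_U$ to the two diagonal blocks and adds the results. This is a twisting datum, because every $\mu f$ is block diagonal and the image of $w$ is radical.

Now $p\cdot1_\Lambda=[\varepsilon,0]$. All three maps in the triangle $\Lambda\xrightarrow\varepsilon\Lambda\to U\to\Sigma\Lambda$ are radical. So its complex has zero differentials, and the zero lift is standard. Thus $\Lambda/p\cong U$ in the twist, while $p\cdot1_U=[\omega,0]\ne0$.

### 7.3. Parts 1 and 2

Use Example 4.2, and put

$$A_0=B\ltimes L,\qquad A=A_0[\varepsilon]/(\varepsilon^2).$$

Extend $\nu$ to $A_0\to B\to R$. Regard $\lambda$ as a map of $A_0$-bimodules $R\cong N\to L\subset A_0$.

Base change and Morita equivalence give an exact functor $\nu\colon K^b(\operatorname{proj}A)\to\mathcal T_K$. The map $\lambda$ gives natural maps

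$$\operatorname{Hom}(\nu X,\nu Y)=H^0\operatorname{Hom}_A(X,Y\otimes_AR[\varepsilon]/(\varepsilon^2))\longrightarrow\operatorname{Hom}(X,Y),$$

which commute with $\Sigma$. Put $\mu=\mu_U\nu$ and $w=\lambda w_U$. Then $\mu w=0$, because $\nu$ kills $L$. Let $\mathcal T$ be the resulting twist of $K^b(\operatorname{proj}A)$.

By Proposition 3.2, $\mathcal T$ is a Hom-finite Krull–Schmidt $k$-linear triangulated category. Since $\mu$ vanishes on $\operatorname{proj}A$, this is still a full subcategory of $\mathcal T$. By Proposition 3.2(1), it generates $\mathcal T$, and $\mathcal T(A,\Sigma^nA)=0$ for $n\ne0$. For the same reason, the usual bounded weight structure of $K^b(\operatorname{proj}A)$ is also one on $\mathcal T$.

Say that a pair of objects $(P,C)$ of an additive category *splits* if the ring homomorphism

$$\operatorname{End}(C)\to\operatorname{End}_{\operatorname{End}(P)}(\operatorname{Hom}(P,C))\tag{7.1}$$

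has a ring section. Fully faithful additive functors preserve and reflect this property.

**(a)** *Let $P$ be an object of an additive category $\mathcal A$ with $\operatorname{End}(P)=A$, and let $C$ be the cone of $\varepsilon\colon P\to P$ in $K^b(\mathcal A)$. Then $(P,C)$ splits.*

Here $\operatorname{Hom}(P,C)=A/\varepsilon A$, so the target of (7.1) is $A_0$. A section sends $a\in A_0$ to the chain map $(a,a)$.

**(b)** *Let $C$ be the cone of $\varepsilon\colon A\to A$ in $\mathcal T$. Then $(A,C)$ does not split.*

Since $\mu A=0$, we may take $C=(A\xrightarrow\varepsilon A)$. Before twisting, $\operatorname{End}(C)=A_0\oplus A_0\omega$. We have $\mu C=R$ in degree zero, and $w(n)=\lambda(n)\omega$. So in $\mathcal T$ the map (7.1) is the projection

$$\frac{\{(a+a'\omega,r):r\in\tilde R\text{ lifts }\nu(a)\}}{\{(\lambda(n)\omega,-n):n\in N\}}\longrightarrow A_0.$$

Restrict this extension to $B\subset A_0$, and factor out the ideal $B\omega$ of the restricted ring. The result is $\tilde B\to B$. A section of (7.1) would therefore split Example 4.2, which is impossible.

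*Part 1.* An exact functor in either direction that restricts to the identity of $\operatorname{proj}A$ is bijective on all groups $\operatorname{Hom}(P,\Sigma^nP')$ with $P,P'\in\operatorname{proj}A$. By dévissage it is fully faithful. It sends the cone of $\varepsilon$ to the cone of $\varepsilon$, contradicting (a) and (b).

*Part 2.* The category $\mathcal S=\operatorname{proj}A*\Sigma\operatorname{proj}A$ is the extended coheart of the weight structure. So it is reduced 0-Auslander, with projectives $\operatorname{proj}A$ and injectives $\Sigma\operatorname{proj}A$ [GNP2, Lemma 5.9]. We have $\mathcal T(\Sigma A,A)=0$.

Suppose that $\mathcal S\simeq K^{[-1,0]}(\mathcal A)$ as extriangulated categories. The projective $A$ then corresponds to a summand of an object of $\mathcal A$. Let $\mathcal A'$ be the idempotent completion of $\mathcal A$. We obtain a fully faithful functor $\mathcal S\to K^b(\mathcal A')$ that sends $A$ into $\mathcal A'$, up to isomorphism, and sends conflations to triangles. Applied to the conflation $A\xrightarrow\varepsilon A\to C$, it again contradicts (a) and (b). ∎
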